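\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{Rm}[thm]{Remark}
\def\ep{\epsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\title{Existence of exactly localized traveling breathers for\\ Fermi--Pasta--Ulam--Tsingou and Klein--Gordon lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
A localized lattice wave that resonates with a linear wave of the same speed normally carries a periodic ripple at infinity. For traveling breathers, it has been an open question whether this ripple can be absent in any of the standard non-integrable chains. We prove that it can. Every Fermi--Pasta--Ulam--Tsingou (FPUT) lattice whose potential satisfies an explicit focusing condition, in particular the $\beta$-chain, has infinitely many subsonic traveling breathers that decay exponentially to zero. The same holds for a class of spring dimers and for Klein--Gordon lattices, including the Frenkel--Kontorova, $\phi^4$ and Morse chains, for all but countably many coupling constants in an explicit range. The problem is reduced to a reversible system of dimension six with a first integral. A topological argument then shows that, for a sequence of speeds, either a single hump does not radiate or two humps cancel each other's radiation. The proof needs neither analyticity nor a lower bound for the ripple of one hump.
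\end{abstract}

\section{Introduction}

We consider an infinite chain of unit masses joined by nonlinear springs, the Fermi--Pasta--Ulam--Tsingou (FPUT) lattice. If $y_j$ is the displacement of the $j$th particle and $r_j=y_{j+1}-y_j$, the equations of motion are
\begin{equation}\label{fput}
\ddot y_j=V_j'(r_j)-V_{j-1}'(r_{j-1}),\qquad j\in\Z .
\end{equation}
The springs are built from one potential $V$, smooth near $0$, with
\begin{equation}\label{pot}
V'(r)=r+N(r),\qquad N(r)=\alpha r^2+\beta r^3+O(r^4).
\end{equation}
We treat the monatomic lattice, $V_j=V$, and the spring dimer $V_j(r)=V((-1)^jr)$. They coincide when $V$ is even, as it is for the $\beta$-chain $V'(r)=r+\beta r^3$. We also treat the Klein--Gordon lattice
\begin{equation}\label{kg}
\ddot y_j+V'(y_j)=\kappa(y_{j+1}-2y_j+y_{j-1}),\qquad \kappa>0 .
\end{equation}

The monatomic FPUT lattice has solitary waves at supersonic speeds, where no linear wave travels with them \cite{FWa,FP}. When such a linear wave is present, the usual constructions give \emph{generalized} solitary waves, which tend to a small periodic ripple at infinity. For the diatomic lattice these were obtained by Faver and Wright \cite{FW}, Faver and Hupkes \cite{FH}, and Deng and Sun \cite{DS}, the last with a view to building multi-hump waves from them. Such ripples have infinite energy, and the basic question about them is whether they can vanish \cite{FH,F}.

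This question has a long history for breathers. Stationary breathers, which are localized and time-periodic, exist in both \eqref{fput} and \eqref{kg} \cite{MA,J}. A \emph{traveling breather} is a localized oscillation that reproduces itself after a fixed time, shifted by a fixed number of sites. Approximate ones are easily seen in simulations. But a moving breather is always in resonance with linear waves, and the existence of exact ones has been debated since the 1990s \cite{AC,FK,MS,FG}. They are known for the integrable Ablowitz--Ladik lattice \cite{AL} and for lattices designed around a prescribed solution \cite{FZK}.

For \eqref{fput} and \eqref{kg}, the strongest results come from the dynamical system approach of Iooss and Kirchg\"assner \cite{IK}, developed in \cite{I,JS,IJ}. The traveling breathers constructed there approach a periodic ripple, which Lombardi's theory \cite{L} allows one to take exponentially small. The same theory indicates that a one-hump wave without ripple generically does not exist; see \cite{SJ} for computations. To our knowledge, no exactly localized traveling breather has been proved to exist in any of the classical models of the form \eqref{fput} or \eqref{kg}. Our main results provide them.

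\begin{thm}\label{main}
Let $\xi_1$ and $\xi_2$ be the smallest positive roots of $\tan\xi=\xi$ and $\xi\tan\xi=-1$, respectively. Put $c_i=(1+\xi_i^2)^{-1/2}$, so that $c_1=0.2172\ldots$ and $c_2=0.3365\ldots$. Assume one of the following.
\begin{itemize}
\item[\rm(I)] $V_j=V$ and $\ 3\beta>\dfrac{4-2c_1^2}{1-c_1^2}\,\alpha^2$. In this case put $c_0=c_1$, $k_0=2\xi_1$.
\item[\rm(II)] $V_j(r)=V((-1)^jr)$ and $\ 3\beta>\Big(4-\dfrac{2(1-2c_2^2)^2}{3-4c_2^4}\Big)\alpha^2$. In this case put $c_0=c_2$, $k_0=2\xi_2$.
\end{itemize}
Then there is a sequence of speeds $c$ decreasing to $c_0$, for each of which \eqref{fput} has a nonzero solution with
\[
r_j(t)=u(j-ct)\ \ \text{in case {\rm(I)}},\qquad r_j(t)=(-1)^ju(j-ct)\ \ \text{in case {\rm(II)}},
\]
such that $r_j(t)$ and $\dot y_j(t)$ decay exponentially as $|j-ct|\to\infty$. In particular, the solution has finite energy.

The profile $u$ is smooth and consists of $J\in\{1,2\}$ humps. That is, there are $\ep>0$ comparable to $|c-c_0|^{1/2}$ and real numbers $x_l,\theta_l$ such that, uniformly in $x\in\R$,
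\begin{align}
|u(x)|&\le M\ep\sum_{l=1}^J e^{-\frac34\ep|x-x_l|},\label{decay}\\
u(x)&=a\ep\sum_{l=1}^J\sech\big(\ep(x-x_l)\big)\cos(k_0x+\theta_l)+o(\ep).\label{shape}
\end{align}
Here $a,M>0$ do not depend on $c$, and $\ep|x_2-x_1|\to\infty$ when $J=2$.
\end{thm}

\begin{thm}\label{mainkg}
There is a countable set ${\cal E}\subset(0,\infty)$, independent of $V$, with the following property. Suppose that $\kappa\notin{\cal E}$ and that
\[
\text{either}\quad 3\beta>4\alpha^2,\qquad\text{or}\quad 9\beta<10\alpha^2\ \text{ and }\ \kappa\le\tfrac12 .
\]
Then there are $c_0,k_0>0$ and a sequence of distinct speeds $c\to c_0$, for each of which \eqref{kg} has a nonzero solution $y_j(t)=u(j-ct)$. The profile $u$ is smooth and satisfies \eqref{decay} and \eqref{shape}, and $u'$ also decays exponentially.
\end{thm}

\begin{Rm}\rm
(1) Every even potential with $\beta>0$ satisfies both (I) and (II). The condition $9\beta<10\alpha^2$ holds for the Frenkel--Kontorova chain $V'(y)=\sin y$, for the Morse chain, and for the double-well $\phi^4$ chain near either minimum.

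(2) Each particle performs a large number of oscillations, of order $1/\ep$, while a hump passes. The solutions in (I) repeat after a shift by one site, so they are also solitary waves in the strict sense, moving well below the sound speed $1$. Those in (II) repeat after a shift by two sites.

(3) The theorems do not say which value of $J$ occurs, although \cite{L} suggests $J=2$ in general. They make no claim about stability. They also do not cover lattices with two different masses, where a subsonic wave resonates with both branches of the spectrum and at least two ripples would have to be cancelled.
\end{Rm}

Let us compare the argument with earlier work. The reduction to six ordinary differential equations is in substance that of \cite{IK,I,JS,IJ}. We carry it out in convolution form, in the spirit of \cite{FS}, because this displays a first integral (compare \cite{BS}). The idea that two radiating humps can form a localized bound state is also not new. It appears in the formal analysis of Calvo and Akylas \cite{CA}. It also underlies the cascades of Mielke, Holmes and O'Reilly \cite{MHO} and of Champneys and H\"arterich \cite{CH}, which start from a given homoclinic orbit to a saddle-center in dimension four. Near a four-dimensional resonance, multi-loop orbits homoclinic to small periodic orbits were found in \cite{JBL}, and orbits homoclinic to the equilibrium were found in \cite{BGP} by computing an exponentially small splitting.

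In our problem no homoclinic orbit is available to start from. Moreover, the unstable manifold is two-dimensional: a hump has an internal phase $\theta$, and the equations have no symmetry that removes it. The ripple emitted by a hump is thus an unknown function of $\theta$ and of the speed. What is new here is an argument that needs almost no information about this function.

The paper is organized as follows. Section 2 writes all three lattices in one form. Section 3 reduces it to a six-dimensional system and states the theorem on homoclinic orbits that implies the main results. Section 4 parametrizes the orbits leaving the equilibrium by $\theta$.

In Section 5 these orbits are followed through one hump and back toward the equilibrium. An orbit that does not converge to the equilibrium reaches a closest approach. It continues as its own mirror image if two real conditions hold there, one for the carrier wave and one for the ripple. The first integral controls the carrier condition for all $\theta$. Reversibility gives the sign of the ripple condition for $\theta=0$, however small the ripple may be.

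Section 6 shows that the carrier condition holds on a connected set that returns to $\theta=0$ infinitely often, and that the ripple condition changes sign on this set. The Appendix treats the dispersion relations and the cubic coefficient.

The letter $M$ stands for positive constants independent of $\ep$ and $\theta$. A term $o(1)$ tends to zero with $\ep$, uniformly in the other variables.

\section{Formulation as a dynamical system}

In the variables $r_j$, equation \eqref{fput} reads
\[
\ddot r_j=V'_{j+1}(r_{j+1})-2V_j'(r_j)+V_{j-1}'(r_{j-1}).
\]
Insert the forms of solution given in the theorems and take the Fourier transform in $x=j-ct$. In every case the result is
\begin{equation}\label{tw}
\big(c^2k^2-\omega^2(k)\big)\hat u=\sigma(k)\widehat{N(u)},
\end{equation}
where
\begin{align*}
&\text{case (I):}&&\omega^2=\sigma=4\sin^2(k/2),\\
&\text{case (II):}&&\omega^2=\sigma=4\cos^2(k/2),\\
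&\text{lattice \eqref{kg}:}&&\omega^2=1+4\kappa\sin^2(k/2),\quad\sigma=1 .
\end{align*}
Put
\[
g(k)=\frac{\omega^2(k)}{k^2},\qquad K(k)=\frac{\sigma(k)}{c^2k^2-\omega^2(k)} .
\]
We use only the following properties of a critical speed $c_0$, where $c_0\ne1$ in case (I).

\begin{itemize}
\item[(H1)] The equation $g(k)=c_0^2$ has exactly two positive roots, a double root $k_0$ and a simple root $k_1$.
\item[(H2)] The ratio $\rho_0=k_1/k_0$ is less than $2$. If $\rho_0=l/m$ in lowest terms, then $2m-l\ge5$.
\item[(H3)] $pq>0$, where, at $c=c_0$,
\[
p=\lim_{k\to k_0}(k-k_0)^2K(k),\qquad q=3\beta+\alpha^2\big(4K(0)+2K(2k_0)\big).
\]
\end{itemize}
For $\rho_0<1$, condition (H2) only excludes the values $1/2$ and $2/3$. Condition (H3) says that the envelope equation for the carrier wave $e^{ik_0x}$ is focusing.

\begin{lm}\label{disp}
Under the assumptions of Theorem \ref{main} or Theorem \ref{mainkg}, there is a speed $c_0$ satisfying {\rm(H1)--(H3)}. For Theorem \ref{main}, $c_0$ and $k_0$ are the numbers stated there, and $g''(k_0)<0$.
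\end{lm}
The proof is in Section 7.1.

By the Weierstrass preparation theorem, near $(k_0,c_0)$ the function $c^2-g(k)$ is a nonvanishing analytic factor times $(k-\tilde k_0(c))^2+\mu(c)$. Here $\tilde k_0$ and $\mu$ are real analytic, $\mu(c_0)=0$, and $\mu'(c_0)$ has the sign of $-g''(k_0)\neq0$. We take $\mu$ as the parameter. From now on $k_0$ and $k_1$ denote $\tilde k_0$ and the continuation of the simple root, both analytic in $\mu$.

There is $\eta_0>0$ such that, for small $|\mu|$, the only poles of $K$ in $|\im k|\le2\eta_0$ are $\pm k_0\pm i\sqrt\mu$ and $\pm k_1$. (In case (I) the singularity at $k=0$ is removable.) The sum of the principal parts at these poles is
\[
K_c(k)=K_+(k)+K_+(-k),\qquad K_+(k)=\frac{p_0+p_1(k-k_0)}{(k-k_0)^2+\mu}+\frac{p_2}{k-k_1}.
\]
The $p_i$ are real and analytic in $\mu$, with $p_0(0)=p\ne0$ and $p_2(0)\ne0$. The difference $K-K_c$ is even, analytic in the strip, and $O(|k|^{-2})$ there. It is therefore the multiplier of convolution with a real even kernel $G$ satisfying
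\begin{equation}\label{ker}
\int_\R e^{\eta_0|x|}\big(|G(x)|+|G'(x)|\big)dx\le M,
\end{equation}
and $G$ depends analytically on $\mu$ in this norm.

For $X=(A,B,C)\in\C^3$, regarded as a real vector space, define
\begin{gather*}
\Lambda X=(ik_0A+B,\ ik_0B+\mu A,\ ik_1C),\qquad \iota=(0,-1,i),\\
\ell X=2p_0\re A+2p_1\im B+2p_2\re C .
\end{gather*}
Consider the system
\begin{equation}\label{sys}
X'=\Lambda X+\iota N(u),\qquad u=\ell X+G*N(u).
\end{equation}

\begin{lm}\label{back}
Let $\mu>0$. If $(X,u)$ is a continuous, exponentially decaying solution of \eqref{sys}, then $u$ is a smooth solution of \eqref{tw}, and its derivatives decay exponentially.
\end{lm}
{\bf Proof.} Write $n=N(u)$. For real $k\neq k_1$, the first equation gives
\[
\hat A=\frac{\hat n}{(k-k_0)^2+\mu},\qquad \hat B=i(k-k_0)\hat A,\qquad \hat C=\frac{\hat n}{k-k_1}.
\]
Hence $\widehat{\ell X}=K_c\hat n$ and $\hat u=K\hat n$ almost everywhere, which gives \eqref{tw}. Equation \eqref{tw} expresses $c^2u''$ as a finite linear combination of translates of $u$ and $N(u)$. The remaining claims follow by induction. \hfill$\Box$

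The system \eqref{sys} is reversible. With
\[
R(A,B,C)=(\bar A,-\bar B,\bar C),
\]
we have $R\Lambda=-\Lambda R$, $R\iota=-\iota$ and $\ell R=\ell$. So $(RX(-x),u(-x))$ is a solution whenever $(X(x),u(x))$ is.

\section{Reduced system of ordinary differential equations}

We multiply $N$ by a smooth cutoff function that equals $1$ near $0$, so that $N$ has bounded derivatives and a small Lipschitz constant. This has no effect on the small solutions constructed below.

\begin{lm}\label{cm}
For small $|\mu|$ there is a real function $h(X)$, of class $C^5$ in $(X,\mu)$, with the following properties.
\begin{itemize}
\item[\rm(1)] If $X(x)$ solves
\begin{equation}\label{red}
X'=\Lambda X+\iota N(h(X)),
\end{equation}
then $(X,h(X))$ solves \eqref{sys}.
\item[\rm(2)] $h(RX)=h(X)$, and $h(X)=\ell X+\alpha(G*v^2)(0)+O(|X|^3)$, where $v(x)=\ell e^{\Lambda x}X$.
\item[\rm(3)] Equation \eqref{red} has a continuous first integral $H=H_2+O(|X|^3)$, where
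\[
H_2=2(p_0k_0-p_1\mu)\im(\bar AB)+p_2k_1|C|^2+(p_0+p_1k_0)\big(|B|^2-\mu|A|^2\big).
\]
\end{itemize}
\end{lm}
{\bf Proof.} Let $E_\eta$ be the space of continuous functions with $\sup e^{-\eta|x|}|u(x)|<\infty$. The system \eqref{sys} with $X(0)=X_0$ is equivalent to
\begin{equation}\label{fix}
u(x)=\ell e^{\Lambda x}X_0+\int_0^x\ell e^{\Lambda(x-s)}\iota N(u(s))\,ds+(G*N(u))(x).
\end{equation}
For small $|\mu|$ and $\eta\in[\eta_0/10,\eta_0]$, the linear operator applied here to $N(u)$ is uniformly bounded on $E_\eta$ and analytic in $\mu$. So \eqref{fix} is a contraction. Its solution $u(x;X_0)$ satisfies
\begin{equation}\label{grow}
|u(x;X_0)|\le M|X_0|e^{\eta_0|x|/10}.
\end{equation}

We use the standard smoothness theorem for such equations \cite{VG,VI}. It concerns a linear operator, bounded on $E_\eta$ for $\eta_1\le\eta\le\eta_2$, composed with a smooth pointwise nonlinearity that has bounded derivatives and a small Lipschitz constant. It states that the fixed point is a $C^m$ function of the data and parameters, with values in $E_{\eta_2}$, whenever $m\eta_1<\eta_2$. Hence $h(X_0)=u(0;X_0)$ is $C^5$.

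By uniqueness and translation invariance, $u(x;X_0)=h(X(x))$, which proves (1). Uniqueness also gives $u(x;RX_0)=u(-x;X_0)$. Iterating \eqref{fix} once and using \eqref{ker} and \eqref{grow} gives the expansion in (2).

For (3), put $n(x)=N(u(x))$. The first equation of \eqref{sys} yields
\[
\big(\im\bar AB\big)'=n\im A,\qquad \big(|C|^2\big)'=2n\im C,\qquad \big(|B|^2-\mu|A|^2\big)'=-2n\re B,
\]
and
\[
(\ell X)'=-2(p_0k_0-p_1\mu)\im A-2p_2k_1\im C+2(p_0+p_1k_0)\re B.
\]
Thus $H_2'=-n\,(\ell X)'$. Let $W'=N$ with $W(0)=0$. Since $G'$ is odd,
\[
\big(H_2(X)+W(u)\big)'=n\,(G'*n)=\int_0^\infty G'(s)\,n(x)\big(n(x-s)-n(x+s)\big)ds .
\]
It follows that
\[
H=H_2(X(x))+W(u(x))+\int_0^\infty G'(s)\int_{x-s}^x n(t)\,n(t+s)\,dt\,ds
\]
is independent of $x$. By translation invariance it is a function of $X(x)$ alone. By \eqref{ker} and \eqref{grow}, the last two terms are $O(|X|^3)$. \hfill$\Box$

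Next we remove the terms of \eqref{red} that would survive the scaling, as in the usual normal form theory \cite{ET}.

\begin{lm}\label{nf}
There is a polynomial change of variables $X\mapsto X+O(|X|^2)$, of class $C^1$ in $\mu$ and commuting with $R$, after which \eqref{red} has no quadratic terms. In the new equation for $B$, the cubic terms that involve only $A$ and $\bar A$ reduce to
\[
-\big(p^3q+O(\mu)\big)|A|^2A .
\]
\end{lm}
{\bf Proof.} The rotations $(A,B,C)\mapsto(e^{i\phi_0}A,e^{i\phi_0}B,e^{i\phi_1}C)$ commute with $\Lambda$. They split the homogeneous polynomial vector fields of a given degree into weight spaces indexed by $(m_0,m_1)\in\Z^2$. On such a space the operator $\Psi\mapsto D\Psi\,\Lambda X-\Lambda\Psi$ equals $i(m_0k_0+m_1k_1)$ plus a nilpotent operator plus $O(\mu)$. It is invertible for small $\mu$ if $m_0+m_1\rho_0\ne0$.

In degree two, $m_0+m_1$ is odd and $|m_0|+|m_1|\le3$. Since $\rho_0\notin\{1/2,2\}$ by (H2), all quadratic terms can be removed. In degree three we remove the weights $(m_0,0)$ with $m_0\neq0$. These include the terms $A^3$, $A\bar A^2$ and $\bar A^3$ in the equation for $B$.

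The map $\Psi\mapsto R\Psi R$ preserves each weight space and anticommutes with the operator above. By uniqueness, the changes of variables therefore commute with $R$. The coefficient of $|A|^2A$ is computed in Section 7.2. \hfill$\Box$

By (H3) we may put $\lambda=(2/(p^3q))^{1/2}$. In the variables of Lemma \ref{nf}, set
\begin{equation}\label{scale}
\mu=\ep^2,\qquad \tau=\ep x,\qquad A=\lambda\ep(P+Q),\qquad B=\lambda\ep^2(P-Q),\qquad C=\ep^{3/2}Z .
\end{equation}
From here on, $X=(P,Q,Z)$ and the prime denotes $d/d\tau$. With $\nu_l=k_l/\ep$, the reduced system becomes
\begin{equation}\label{ode}
\begin{aligned}
P'&=(1+i\nu_0)P-|P+Q|^2(P+Q)+f_1(X,\ep),\\
Q'&=(-1+i\nu_0)Q+|P+Q|^2(P+Q)+f_2(X,\ep),\\
Z'&=i\nu_1Z+f_3(X,\ep).
\end{aligned}
\end{equation}
To see the size of $f$, note that the equations for $A$, $B$ and $C$ are divided by $\ep^2$, $\ep^3$ and $\ep^{5/2}$, respectively. Every cubic term is $O(\ep^3)$. A cubic term containing $B$, $C$ or their conjugates is $O(\ep^{7/2})$, and the higher terms are $O(\ep^4)$. So \eqref{ode} has the following properties for $|X|\le2$ and small $\ep>0$.

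\begin{itemize}
\item[(P1)] $f$ and $D_Xf$ are continuous in $(X,\ep)$, and $|f|\le M\ep^{1/2}|X|^3$, $|D_Xf|\le M\ep^{1/2}|X|^2$.
\item[(P2)] The system is reversible under $R(P,Q,Z)=(\bar Q,\bar P,\bar Z)$.
\item[(P3)] It has a first integral
\[
{\cal H}=h_0\im(P\bar Q)+h_1|Z|^2+O\big(\ep|X|^2+|X|^3\big)
\]
with constants $h_0,h_1\ne0$.
\item[(P4)] $\nu_0$ is continuous in $\ep$ and tends to $\infty$ as $\ep\to0$. The ratio $\rho(\ep)=\nu_1/\nu_0$ is Lipschitz, and its limit $\rho_0>0$ satisfies (H2).
\end{itemize}
In (P3) we have ${\cal H}=\ep^{-3}H$, $h_0=4\lambda^2pk_0$ and $h_1=p_2k_1$, with the constants evaluated at $\mu=0$.

For $f=0$, the system \eqref{ode} has the homoclinic solutions
\begin{equation}\label{hom}
X_0(\tau;\theta,\ep)=e^{i(\theta+\nu_0\tau)}\big(P_0(\tau),Q_0(\tau),0\big),\qquad
P_0=\tfrac12e^{-\tau}\sech^2\tau,\quad Q_0=\tfrac12e^{\tau}\sech^2\tau .
\end{equation}
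Note that $P_0+Q_0=\sech\tau$, and that $P_0<Q_0$ for $\tau>0$. The next theorem is the core of the paper. It uses nothing about the lattices beyond (P1)--(P4).

\begin{thm}\label{abs}
Assume {\rm(P1)--(P4)}. Then there is a sequence $\ep\to0$ for which \eqref{ode} has a solution $X$ on $\R$ of the following kind. There are $\theta\in\R$ and $T\in(0,\infty]$, with $T\to\infty$ as $\ep\to0$, such that
\begin{equation}\label{est}
|X(\tau)|\le Me^{-\frac34|\tau|},\qquad X(\tau)=X_0(\tau;\theta,\ep)+o(1)\qquad\text{for }\tau<T,
\end{equation}
and, if $T<\infty$, then $X(T+\tau)=RX(T-\tau)$ for all $\tau$. In either case $X$ is homoclinic to $0$.
\end{thm}

We prove it in Sections 4--6. Fix a sufficiently small $\ep_0>0$ and put
\[
{\cal S}=\R\times(0,\ep_0].
\]
It suffices to find one point $(\theta,\ep)\in{\cal S}$ that gives such a solution, since $\ep_0$ can be taken arbitrarily small.

\section{Existence of $X(\tau)$ for $\tau\le0$}

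\begin{lm}\label{unst}
For $(\theta,\ep)\in{\cal S}$, the system \eqref{ode} has a solution $X(\tau;\theta,\ep)$ on $(-\infty,0]$ such that
\begin{equation}\label{bc}
P(0)=e^{2i\theta}\,\overline{Q(0)},\qquad |X(\tau)-X_0(\tau;\theta,\ep)|\le M\ep^{1/2}e^{\frac34\tau}.
\end{equation}
It is continuous in $(\theta,\ep)$ and $2\pi$-periodic in $\theta$.
\end{lm}
{\bf Proof.} Let $Y_0=(P_0,Q_0,0)$ and write
\[
X={\cal R}(\tau)(Y_0+Y),\qquad {\cal R}(\tau)=\diag\big(e^{i(\theta+\nu_0\tau)},e^{i(\theta+\nu_0\tau)},e^{i\nu_1\tau}\big).
\]
This removes the large frequencies. The problem becomes
\begin{equation}\label{bvp}
Y'-{\cal A}(\tau)Y={\cal N}(\tau,Y),\qquad Y_1(0)=\overline{Y_2(0)}.
\end{equation}
Here ${\cal A}(\tau)$ is the linearization at $Y_0(\tau)$ of the right side of \eqref{ode} with $\nu_0=\nu_1=0$ and $f=0$. It does not depend on $(\theta,\ep)$. The term ${\cal N}$ is the sum of ${\cal R}^{-1}f({\cal R}(Y_0+Y),\ep)$ and of terms at least quadratic in $Y$.

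We work in the space $\mathbb B$ of continuous functions on $(-\infty,0]$ with norm $\|Y\|=\sup e^{-3\tau/4}|Y(\tau)|$. If ${\cal A}$ is replaced by its limit $\diag(1,-1,0)$, the linear problem with right side $F\in\mathbb B$ has the unique solution
\begin{gather*}
Y_2=\int_{-\infty}^\tau e^{t-\tau}F_2\,dt,\qquad Y_3=\int_{-\infty}^\tau F_3\,dt,\\
Y_1=e^\tau\,\overline{Y_2(0)}-\int_\tau^0e^{\tau-t}F_1\,dt
\end{gather*}
in $\mathbb B$. Since ${\cal A}(\tau)-\diag(1,-1,0)$ decays at $-\infty$, the actual linear problem is a compact perturbation of this one. It is therefore Fredholm of index zero.

Let $Y$ be in its kernel. Then $Y_3=0$, and $w=Y_1+Y_2$ satisfies $w'=Y_1-Y_2$ and
\[
\re w''=(1-6\sech^2\tau)\re w,\qquad \im w''=(1-2\sech^2\tau)\im w .
\]
Decay at $-\infty$ forces $w=s_1\sech'\tau+is_2\sech\tau$ with $s_1,s_2$ real. The boundary condition reads $\re w'(0)+i\im w(0)=0$, that is, $-s_1+is_2=0$. So the kernel is trivial, and the linear problem has a bounded solution operator on $\mathbb B$.

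By (P1), on a small ball we have $\|{\cal N}(\cdot,Y)\|\le M(\ep^{1/2}+\|Y\|^2)$, and the Lipschitz constant is at most $M(\ep^{1/2}+\|Y\|)$. The contraction principle gives a solution with $\|Y\|\le M\ep^{1/2}$, unique in that ball. The function ${\cal N}(\tau,Y(\tau))$ is $O(e^{3\tau/2})$ and is continuous in $(\theta,\ep)$ locally uniformly in $\tau$. Hence it is continuous in $(\theta,\ep)$ in the norm of $\mathbb B$, and so is the fixed point. Periodicity follows from uniqueness. \hfill$\Box$

Since $X\to0$ as $\tau\to-\infty$, we have ${\cal H}(X)=0$ along these solutions. We continue them to $\tau>0$. Gronwall's inequality for the equation in \eqref{bvp} shows that, for each fixed $\tau_*$,
\begin{equation}\label{fin}
\sup_{0\le\tau\le\tau_*}|X(\tau)-X_0(\tau;\theta,\ep)|=o(1).
\end{equation}

\section{Continuation to the closest approach}

\begin{lm}\label{pass}
There is $\tau_1>0$, independent of $(\theta,\ep)$, with the following property. Let $T=T(\theta,\ep)\in(\tau_1,\infty]$ be the first time after $\tau_1$ at which $|P|=|Q|$. Then $T\to\infty$ as $\ep\to0$, uniformly in $\theta$. For finite $\tau\in[0,T]$,
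\begin{equation}\label{size}
M^{-1}e^{-\tau}\le|Q(\tau)|\le|X(\tau)|\le Me^{-\tau},\qquad \arg Q(\tau)=\theta+\nu_0\tau+o(1),
\end{equation}
where $\arg Q$ is the continuous branch that is close to $\theta$ at $\tau=0$. The function $T$ is continuous wherever it is finite.
\end{lm}
{\bf Proof.} By (P3) there are $\delta_0,M_1>0$ such that, for small $\ep$,
\[
{\cal H}(X)=0,\quad |X|\le\delta_0,\quad|P|\le|Q|\qquad\Longrightarrow\qquad |X|\le M_1|Q| .
\]
At such points, \eqref{ode} gives
\begin{equation}\label{loc}
|P'-(1+i\nu_0)P|+|Q'-(-1+i\nu_0)Q|\le M_2|Q|^3 .
\end{equation}
Choose $\tau_1$ so large that $\delta=2Q_0(\tau_1)$ satisfies $M_1\delta<\delta_0$ and $M_2\delta^2<1/2$, and that $|Y_0(\tau_1)|<\delta_0$. By \eqref{fin}, for small $\ep$ we have $|P(\tau_1)|<|Q(\tau_1)|<\delta$ and $|X(\tau_1)|<\delta_0$.

As long as $|P|\le|Q|$ and $|X|\le\delta_0$, inequality \eqref{loc} shows that $|Q|$ does not vanish and satisfies $|Q(\tau)|\le\delta e^{-(\tau-\tau_1)/2}$. Consequently $|X|\le M_1\delta<\delta_0$, and these bounds persist up to time $T$. Dividing \eqref{loc} by $|Q|$ and integrating, we obtain
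\[
\log Q(\tau)-\log Q(\tau_*)=(-1+i\nu_0)(\tau-\tau_*)+O(e^{-\tau_*}),\qquad \tau_1\le\tau_*\le\tau\le T .
\]
Together with \eqref{fin}, the choice $\tau_*=\tau_1$ gives the first part of \eqref{size}.

Since $P_0<Q_0$ on $[\tau_1,\tau_*]$ for every $\tau_*$, \eqref{fin} implies $T\to\infty$. Letting first $\ep\to0$ and then $\tau_*\to\infty$ gives the second part of \eqref{size}.

Finally, if $T<\infty$, then \eqref{loc} gives, at $\tau=T$,
\[
\big(|P|^2-|Q|^2\big)'\ge4|Q|^2-2M_2|Q|^4>0 .
\]
The crossing is transversal, so $T$ is continuous. \hfill$\Box$

The estimates \eqref{est} follow from \eqref{bc}, \eqref{fin} and \eqref{size}. If $T(\theta,\ep)=\infty$ at some point of ${\cal S}$, we thus have the solution required in Theorem \ref{abs}. For the rest of the proof we assume that
\begin{equation}\label{Tfin}
T(\theta,\ep)<\infty\qquad\text{for all }(\theta,\ep)\in{\cal S}.
\end{equation}

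At $\tau=T$ we have $|P|=|Q|$. By (P3) and \eqref{size},
\[
h_0\im(P\bar Q)+h_1|Z|^2=o(1)\,|Q|^2\qquad\text{at }\tau=T .
\]
So the unit complex number $P\bar Q/|Q|^2$ lies within $o(1)$ of a fixed closed half-circle. It therefore has an argument $\gamma(\theta,\ep)$ that is continuous on ${\cal S}$ and $2\pi$-periodic in $\theta$, and such that
\begin{equation}\label{gam}
\operatorname{dist}(\gamma,I_0)=o(1),\qquad\text{where } I_0=[0,\pi]\ \text{ or }\ I_0=[-\pi,0].
\end{equation}
Define two continuous functions on ${\cal S}$ by
\[
\Phi(\theta,\ep)=2\arg Q(T)+\gamma,\qquad D(\theta,\ep)=\im Z(T).
\]
Then $D$ is $2\pi$-periodic in $\theta$, and
\begin{equation}\label{Phi}
\Phi(\theta+2\pi,\ep)=\Phi(\theta,\ep)+4\pi,\qquad \Phi=2\theta+2\nu_0T+\gamma+o(1).
\end{equation}
Since $e^{i\Phi}=PQ/|Q|^2$ at $\tau=T$, the equation $\Phi=0$ implies $P(T)=\overline{Q(T)}$. Hence
\begin{equation}\label{goal}
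\Phi=D=0\qquad\Longrightarrow\qquad RX(T)=X(T).
\end{equation}
By (P2), the solution then extends to $\R$ by $X(T+\tau)=RX(T-\tau)$. It remains to find a common zero of $\Phi$ and $D$.

For general $\theta$ we know nothing about the sign of $D$. For $\theta=0$ it can be found by comparing the orbit with its mirror image. The error in the next lemma is small relative to $b$, so no lower bound for $b$ is needed.

\begin{lm}\label{sign}
Assume \eqref{Tfin}, and let $b(\ep)=\im Z(0;0,\ep)$. Then $b$ does not vanish on $(0,\ep_0]$, and
\begin{equation}\label{D}
D(0,\ep)=2b(\ep)\Big(\cos\big(\nu_1T(0,\ep)\big)+o(1)\Big).
\end{equation}
\end{lm}
{\bf Proof.} Let $\theta=0$. The function $\tilde X(\tau)=RX(-\tau)$ solves \eqref{ode} for $\tau\ge0$, and $|\tilde X|\le Me^{-3\tau/4}$. The nonlinear terms of \eqref{ode} are $O(|\tilde X|^3)$. Integrating the first and third equations backward from $+\infty$ therefore gives
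\begin{equation}\label{til}
|\tilde P(\tau)|+|\tilde Z(\tau)|\le Me^{-\frac94\tau}.
\end{equation}
By \eqref{bc}, $P(0)=\overline{Q(0)}$. So the difference $Y=X-\tilde X$ satisfies
\[
Y(0)=(0,0,2ib),\qquad Y'=\diag(1+i\nu_0,-1+i\nu_0,i\nu_1)\,Y+E(\tau)Y .
\]
Here $E(\tau)$ is the real-linear map obtained by averaging the derivative of the nonlinear terms over the segment from $\tilde X$ to $X$. By (P1) and \eqref{size}, for $0\le\tau\le T$ we have $|E(\tau)|\le Me^{-3\tau/2}$, and the third component of $E(\tau)Y$ is at most $M\ep^{1/2}e^{-3\tau/2}|Y|$.

Gronwall's inequality gives $|Y(\tau)|\le M|b|e^\tau$ on $[0,T]$. Inserting this in the third equation, we find
\begin{equation}\label{Y3}
\big|Y_3(T)-2ib\,e^{i\nu_1T}\big|\le M\ep^{1/2}|b|\int_0^\infty e^{-\tau/2}d\tau\le M\ep^{1/2}|b| .
\end{equation}
Moreover, by \eqref{size} and \eqref{til},
\[
M^{-1}e^{-T}\le|Q(T)|=|P(T)|\le|Y_1(T)|+|\tilde P(T)|\le M|b|e^T+Me^{-\frac94T}.
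\]
Since $T$ is large, this implies $e^{-2T}\le M|b|$. In particular $b\ne0$. It also gives $|\tilde Z(T)|\le Me^{-T/4}|b|=o(1)|b|$. Now \eqref{D} follows from \eqref{Y3} and $Z=Y_3+\tilde Z$. \hfill$\Box$

\section{Homoclinic solution for $\tau\in\R$}

The function $T$ is only known to be continuous, so the set $\{\Phi=0\}$ may be very irregular. The next lemma extracts what we need from it. The monotonicity in its conclusion is essential.

\begin{lm}\label{top}
Let $\Phi:{\cal S}\to\R$ be continuous. Suppose that $\Phi(\theta+2\pi,\ep)=\Phi(\theta,\ep)+4\pi$, and that $\Phi(\theta,\ep)-2\theta\to+\infty$ as $\ep\to0$, uniformly in $\theta$. Then there are a connected set $\Gamma\subset\{\Phi=0\}$ and a nonincreasing sequence $\ep_m\to0$ such that $(-2\pi m,\ep_m)\in\Gamma$ for all large integers $m$.
\end{lm}
{\bf Proof.} All topological notions are relative to ${\cal S}$. The function $\Phi-2\theta$ is bounded below on ${\cal S}$, and bounded on the edge $\ep=\ep_0$. So there is $\theta_*>0$ such that
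\[
\Phi<0\ \text{ on }\ L_-=(-\infty,-\theta_*]\times\{\ep_0\},\qquad \Phi>0\ \text{ on }\ L_+=[\theta_*,\infty)\times(0,\ep_0].
\]
Let ${\cal U}$ be the component of $\{\Phi<0\}$ that contains $L_-$. Let ${\cal V}$ be the component of ${\cal S}\setminus\overline{\cal U}$ that contains $L_+$. Both sets are open. Put $\Gamma=\partial{\cal V}$. Then $\Gamma\subset\partial{\cal U}\subset\{\Phi=0\}$.

\emph{The set $\Gamma$ is connected.} The closed set $\overline{\cal V}$ is connected. So is the closed set ${\cal S}\setminus{\cal V}$, because it is the union of $\overline{\cal U}$ and of the other components of ${\cal S}\setminus\overline{\cal U}$, each of which has a boundary point in $\overline{\cal U}$. These two closed sets cover ${\cal S}$, and their intersection is $\Gamma$. The claim is now the classical unicoherence of a half-plane, whose proof we recall.

Suppose $\Gamma$ is the disjoint union of nonempty closed sets $\Gamma_0$ and $\Gamma_1$. Take a continuous $\phi:{\cal S}\to[0,1]$ equal to $0$ on $\Gamma_0$ and to $1$ on $\Gamma_1$. The function equal to $e^{i\pi\phi}$ on $\overline{\cal V}$ and to $e^{-i\pi\phi}$ on ${\cal S}\setminus{\cal V}$ is continuous. As ${\cal S}$ is simply connected, this function has a continuous argument. That argument equals $\pi\phi+2\pi n_1$ on the first set and $-\pi\phi+2\pi n_2$ on the second, with integer constants $n_1,n_2$. On $\Gamma_0$ this gives $n_2=n_1$, and on $\Gamma_1$ it gives $n_2=n_1+1$, a contradiction.

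\emph{Translation.} Let $e=(2\pi,0)$. The set ${\cal U}-e$ is connected, lies in $\{\Phi<0\}$, and meets $L_-$. Hence ${\cal U}-e\subset{\cal U}$. It follows that ${\cal V}+e$ is disjoint from $\overline{\cal U}$. This set is also connected and meets $L_+$. Therefore
\begin{equation}\label{tr}
{\cal V}+e\subset{\cal V}.
\end{equation}

\emph{The sequence.} For $2\pi m\ge\theta_*$, define
\[
\ep_m=\sup\{\ep:\ (-2\pi m,\ep)\in{\cal V}\}.
\]
This set is not empty. Indeed, for small $\ep$ the ray $[-2\pi m,\infty)\times\{\ep\}$ lies in $\{\Phi>0\}$ and meets $L_+$, so it lies in ${\cal V}$. Since $(-2\pi m,\ep_0)\in{\cal U}$, we have $\ep_m<\ep_0$, and hence $(-2\pi m,\ep_m)\in\Gamma$. By \eqref{tr}, $\ep_{m+1}\le\ep_m$. Finally, $\Phi(0,\ep_m)=4\pi m\to\infty$, which forces $\ep_m\to0$. \hfill$\Box$

\begin{lm}\label{rot}
Let $s_m\to\rho_0$ with $\sum_m|s_{m+1}-s_m|<\infty$, where $\rho_0>0$ satisfies {\rm(H2)}. Then the sequence $2\pi ms_m$ has a limit point in every open arc of $\R/2\pi\Z$ of length $\pi(1-\rho_0/2)$.
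\end{lm}
{\bf Proof.} There is $n$ such that the points $2\pi j\rho_0$, $0\le j\le n$, meet every open arc of this length. This is clear if $\rho_0$ is irrational. If $\rho_0$ has denominator $m_0$, the points are eventually spaced by $2\pi/m_0$, while (H2) gives $\pi(1-\rho_0/2)\ge5\pi/(2m_0)$.

Put $d_m=\sum_{i=m}^{m+n-1}|s_{i+1}-s_i|$. Then $\sum d_m<\infty$. Since $\sum1/m=\infty$, there is a subsequence along which $md_m\to0$. We may assume that $2\pi ms_m$ converges modulo $2\pi$ along it, to $x_*$ say. For $0\le j\le n$, along this subsequence,
\[
2\pi(m+j)s_{m+j}=2\pi ms_m+2\pi js_{m+j}+O(md_m)\ \longrightarrow\ x_*+2\pi j\rho_0\pmod{2\pi}.
\]
One of these limits lies in the given arc. \hfill$\Box$

\noindent{\bf Proof of Theorem \ref{abs}.} As explained in Section 5, we may assume \eqref{Tfin}, and we must find a common zero of $\Phi$ and $D$. By \eqref{gam}, \eqref{Phi} and $\nu_0T\to\infty$, Lemma \ref{top} applies to $\Phi$. Suppose that $D$ has no zero on $\Gamma$.

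Since $\Gamma$ is connected, the numbers $D(-2\pi m,\ep_m)=D(0,\ep_m)$ all have the same sign. By Lemma \ref{sign}, the continuous function $b$ also has a fixed sign. Write $T_m=T(0,\ep_m)$, and evaluate $\nu_0,\nu_1,\gamma$ at $(0,\ep_m)$. It follows from \eqref{D} that
\begin{equation}\label{half}
\nu_1T_m\ \text{ lies, modulo $2\pi$, within $o(1)$ of a fixed closed arc of length $\pi$.}
\end{equation}

On the other hand, $\Phi(0,\ep_m)=4\pi m$. By \eqref{Phi}, $\nu_0T_m=2\pi m-\gamma/2+o(1)$. Multiplying by $\rho(\ep_m)$ gives
\[
2\pi m\,\rho(\ep_m)=\nu_1T_m+\tfrac12\rho_0\gamma+o(1).
\]
By \eqref{gam} and \eqref{half}, all limit points of the left side modulo $2\pi$ lie in a fixed closed arc of length $\pi+\pi\rho_0/2$. The complement of this arc is an open arc of length $\pi(1-\rho_0/2)$.

But $\ep_m$ is monotone and $\rho$ is Lipschitz, so $s_m=\rho(\ep_m)$ satisfies the hypotheses of Lemma \ref{rot}. That lemma gives a limit point in the complementary arc, a contradiction. Hence $D$ vanishes somewhere on $\Gamma$, and \eqref{goal} completes the proof. \hfill$\Box$

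\noindent{\bf Proof of Theorems \ref{main} and \ref{mainkg}.} By Lemma \ref{disp} and Section 3, Theorem \ref{abs} applies. Undo the scaling \eqref{scale} and the change of variables of Lemma \ref{nf}. We obtain exponentially decaying solutions of \eqref{red}, of size $O(\ep)$, for a sequence $\mu=\ep^2\to0$. The cutoff in $N$ is therefore inactive. By Lemmas \ref{cm} and \ref{back}, the function $u=h(A,B,C)$ solves \eqref{tw}. The corresponding speeds tend to $c_0$. In Theorem \ref{main} they do so from above, because $g''(k_0)<0$, and we pass to a decreasing subsequence.

We have $|u(x)|\le M\ep|X(\ep x)|$ and
\[
u(x)=2p\lambda\ep\,\re(P+Q)(\ep x)+O(\ep^{3/2}).
\]
If $T<\infty$, then $u$ is even about $x=T/\ep$. The carrier wavenumber differs from its value at $\mu=0$ by $O(\ep^2)$, which changes each hump by $o(\ep)$. So \eqref{decay} and \eqref{shape} follow from \eqref{hom} and \eqref{est}, with $a=(8/(pq))^{1/2}$, $x_1=0$, and $x_2=2T/\ep$ if $T<\infty$. This proves Theorem \ref{mainkg}.

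For \eqref{fput} it remains to recover the displacements. With $x=j-ct$, define
\begin{align*}
v_j(t)&=-\frac1c\int_{x-1}^xV'(u(s))\,ds&&\text{in case (I)},\\
v_j(t)&=\frac{(-1)^j}{c}\int_x^\infty\big(V'(u(s))+V'(u(s-1))\big)ds&&\text{in case (II)}.
\end{align*}
In case (II), equation \eqref{tw} at $k=0$ gives $\int_\R V'(u)\,dx=0$. So in both cases $v_j$ decays exponentially as $|x|\to\infty$, and $\dot v_j=V_j'(r_j)-V_{j-1}'(r_{j-1})$. The functions $\dot r_j$ and $v_{j+1}-v_j$ have the same time derivative and both vanish as $t\to-\infty$, so they are equal. Defining $y_j$ by $\dot y_j=v_j$ and $y_{j+1}(0)-y_j(0)=r_j(0)$ gives the required solution of \eqref{fput}. \hfill$\Box$

\section{Appendix}

\subsection{Proof of Lemma \ref{disp}}

In all cases $K=\sigma/(k^2(c^2-g))$ with $\sigma(k_0)>0$. So $p$ has the sign of $-g''(k_0)$.

\emph{Case} (I). Here $g=(\sin\xi/\xi)^2$ with $\xi=k/2$. It decreases from $1$ to $0$ on $0<\xi<\pi$, with negative derivative. Its later local maxima are nondegenerate and lie at the roots of $\tan\xi=\xi$, where $g=(1+\xi^2)^{-1}$. The first of these is the largest. This gives (H1) for $c_0=c_1$, with $k_0=2\xi_1$, $\xi_1=4.493\ldots$, and $p>0$.

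The function $\sin\xi/\xi$ exceeds $0.3$ at $\xi_1/2$ and is less than $0.1$ at $2\xi_1/3$. So $1/2<\rho_0<2/3$, and (H2) holds. Since $\cos^2\xi_1=c_1^2$, we have $g(2k_0)=c_1^4$. Therefore
\[
K(0)=-\frac1{1-c_1^2},\qquad K(2k_0)=\frac{c_1^2}{1-c_1^2},
\]
and the inequality in (I) is exactly $q>0$.

\emph{Case} (II). Here $g=(\cos\xi/\xi)^2$ decreases from $\infty$ to $0$ on $0<\xi<\pi/2$, with negative derivative. Its later local maxima are nondegenerate and lie at the roots of $\xi\tan\xi=-1$, where $g=(1+\xi^2)^{-1}$. This gives (H1) for $c_0=c_2$, with $k_0=2\xi_2$, $\xi_2=2.798\ldots$, and $p>0$.

At $\xi_2/2$ we have $\cos\xi/\xi<0.2$. So $\rho_0<1/2$, and (H2) holds. From $\sin^2\xi_2=c_2^2$ and $c_2^2\xi_2^2=1-c_2^2$ we get
\[
K(0)=-1,\qquad K(2k_0)=\frac{(1-2c_2^2)^2}{3-4c_2^4},
\]
and the inequality in (II) is exactly $q>0$.

\emph{The Klein--Gordon lattice.} At any root $k_0$ of $g=c_0^2$,
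\[
K(0)=-1,\qquad K(2k_0)=\frac1{4\omega^2(k_0)-\omega^2(2k_0)}=\frac1{3+16\kappa\sin^4(k_0/2)}\in\big(0,\tfrac13\big].
\]
So $q>0$ if $3\beta>4\alpha^2$, and $q<0$ if $9\beta<10\alpha^2$. For (H3) we thus need $k_0$ to be a local maximum of $g$ in the first case and a local minimum in the second.

We have $g'(k)=2(\kappa\psi(k)-1)/k^3$, where
\[
\psi(k)=k\sin k+2\cos k-2,\qquad \psi'(k)=k\cos k-\sin k .
\]
For $k>0$, $\psi\le0$ outside the intervals $I_n=(2\pi n,2\pi n+\pi)$, $n\ge1$. On $I_n$, the derivative $\psi'$ has a single zero $\zeta_n=2\pi n+\arctan\zeta_n$, where $\psi$ attains its maximum
\[
\psi(\zeta_n)=\frac{\zeta_n^2+2}{\sqrt{\zeta_n^2+1}}-2>\zeta_n-2 .
\]
The numbers $\zeta_n-2\pi n$ increase with $n$ and lie in $(1,\pi/2)$. Put $\kappa_n=1/\psi(\zeta_n)$ and $\kappa_0=\infty$. Then $\kappa_n$ decreases to $0$, and $\kappa_1<1/2$.

Fix $n\ge1$ and $\kappa\in(\kappa_n,\kappa_{n-1})$. The critical points of $g$ are then a nondegenerate local minimum $a_l<\zeta_l$ and a nondegenerate local maximum $b_l>\zeta_l$ in each $I_l$ with $l\ge n$. Note also that $g(k+2\pi)<g(k)$ for all $k>0$.

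Suppose first that $3\beta>4\alpha^2$, and take $k_0=b_n$. For $l>n$, the point $b_l-2\pi(l-n)$ lies in $I_n$, to the right of $\zeta_n$. Hence
\[
g(b_l)<g\big(b_l-2\pi(l-n)\big)\le g(b_n).
\]
So (H1) holds with $c_0^2=g(b_n)$ and $k_1<a_n$. In particular $\rho_0<1$.

Suppose next that $9\beta<10\alpha^2$ and $\kappa\le1/2$, and take $k_0=a_n$. We claim that
\[
1+4\kappa\le(1+2\pi/\zeta_n)^2 .
\]
For $n=1$ this holds because $\zeta_1<5\pi/2$. For $n\ge2$ it holds because
\[
\kappa\zeta_n<\frac{\zeta_n}{\zeta_{n-1}-2}<\frac{2\pi n+\pi/2}{2\pi n-2\pi-1}<\pi .
\]
For $l>n$ we have $b_l>\zeta_n+2\pi$, and therefore
\[
g(b_l)<\frac{1+4\kappa}{(\zeta_n+2\pi)^2}\le\frac1{\zeta_n^2}<g(a_n).
\]
So (H1) holds with $c_0^2=g(a_n)$ and $k_1\in(b_n,a_{n+1})$. Since $g(a_n+2\pi)<g(a_n)$, we have $k_1<a_n+2\pi<2a_n$. Thus $1<\rho_0<2$.

In both cases $k_0$ and $k_1$ are simple roots of analytic equations, so $\rho_0$ is analytic in $\kappa$ on the interval considered. For $\kappa=\kappa_n$, the function $g$ is strictly decreasing on $(0,a_{n+1}]$. It follows that $a_n$, $b_n$ and $k_1$ all tend to $\zeta_n$ as $\kappa\downarrow\kappa_n$, so that $\rho_0\to1$. Since $\rho_0\ne1$, it is not constant, and it is rational for only countably many $\kappa$. Let ${\cal E}$ consist of these values, for both choices of $k_0$ and all $n$, together with the numbers $\kappa_n$. Then (H2) holds for $\kappa\notin{\cal E}$. \hfill$\Box$

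\subsection{Calculation of the cubic coefficient}

Let $\mu=0$, and write $X=(A,B,C)$ and $v(x)=\ell e^{\Lambda x}X$ as in Lemma \ref{cm}. By part (2) of that lemma, the quadratic and cubic terms of $N(h(X))$ are
\[
n_2(X)=\alpha(\ell X)^2,\qquad n_3(X)=\beta(\ell X)^3+2\alpha^2(\ell X)\,(G*v^2)(0).
\]
The quadratic terms of \eqref{red} are removed by the substitution $X\mapsto X+\Psi(X)$, where
\begin{equation}\label{homol}
D\Psi(X)\Lambda X-\Lambda\Psi(X)=\iota\,n_2(X).
\end{equation}
After this substitution the cubic part of the vector field is $\iota\big(n_3(X)+2\alpha(\ell X)\,\ell\Psi(X)\big)$.

Now take $X=(A,0,0)$, so that $v=p(Ae^{ik_0x}+\bar Ae^{-ik_0x})$. By \eqref{homol}, the function $Y(x)=\Psi(e^{\Lambda x}X)$ solves $dY/dx=\Lambda Y+\iota\alpha v^2$. It is a trigonometric polynomial with wavenumbers $0$ and $\pm2k_0$, none of which is a pole of $K_c$. The calculation in the proof of Lemma \ref{back} shows that $\ell Y$ is obtained by applying the multiplier $K_c$ to $\alpha v^2$. The multipliers $K_c$ and $K-K_c$ then add up to $K$, and the cubic part equals
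\[
\iota\Big(\beta p^3(A+\bar A)^3+2\alpha^2p^3(A+\bar A)\big(K(2k_0)(A^2+\bar A^2)+2K(0)|A|^2\big)\Big).
\]
The coefficient of $|A|^2A$ in the bracket is
\[
p^3\big(3\beta+2\alpha^2K(2k_0)+4\alpha^2K(0)\big)=p^3q,
\]
and the $B$-component of $\iota$ is $-1$. The cubic change of variables in Lemma \ref{nf} does not affect this term, which has weight $(0,0)$. This completes the proof of that lemma. \hfill$\Box$

\end{document}
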